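\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\n}{\mathfrak n}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\rin}{\rho_{\rm in}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title{The bottom of the spectrum of a three-dimensional torus with a Brownian fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Remove from the unit torus $\T^3$ the path of a Brownian motion run for time $t$, and let $\lambda_1(t)\le\lambda_2(t)\le\dots$ be the Dirichlet eigenvalues of what remains. We prove the conjecture of van den Berg, Bolthausen and den Hollander that $(\log t/t)^2\,\E[\lambda_1(t)]\to(2\pi)^4/9$, and we determine the fluctuations. The numbers $4\pi^2t\lambda_j(t)^{-1/2}-b(t)$ converge to a Poisson process with intensity $e^{-x}dx$, where $b(t)$ is deterministic and $b(t)-3\log t$ is positive and of exact order $(\log t)^{2/3}$. Each low eigenfunction is asymptotically the ground state of a single ball. We also prove strong laws for the torsional rigidity and for the maximum of the torsion function.

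\medskip\noindent
{\it AMS subject classifications.} 35P15, 35J20, 60G70, 60J65.
\end{abstract}

\section{Introduction}

Section \ref{s11} describes the problem and Section \ref{s12} collects the tools that we take from the literature. The results are in Section \ref{s13}. Section \ref{s14} comments on them and explains how the proofs are arranged.

\subsection{Background and motivation}\label{s11}

Let $\Omega$ be an open subset of $\R^3$ or of a flat torus. We write $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ for its Dirichlet eigenvalues and $\cN(\lambda;\Omega)$ for the number of them in $[0,\lambda]$. The \emph{torsion function} $v_\Omega\in H^1_0(\Omega)$ solves $-\Delta v_\Omega=1$, and $\mathcal T(\Omega)=\int v_\Omega$ is the \emph{torsional rigidity}. All Brownian motions have generator $\Delta$, so $v_\Omega(x)$ is the mean exit time from $\Omega$ starting at $x$.

A Brownian path in three dimensions has zero volume and disconnects nothing, but it has positive capacity. Removing it therefore changes all of these quantities. Van den Berg and den Hollander \cite{BH} estimated the rigidity that a cylinder loses through one such \emph{Brownian fracture}. Their paper continues a study, begun with Bolthausen in \cite{BBH1,BBH2}, whose basic object is
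\[
\Omega_t=\T^3\setminus\beta[0,t],\qquad \T^3=\R^3/\mathbb Z^3,
\]
where $\beta$ is a Brownian motion on $\T^3$. We start $\beta$ from the uniform distribution, which does not affect the law of the spectrum or of the rigidity. Put
\[
\lambda_j(t)=\lambda_j(\Omega_t),\qquad r_t=\frac{3\log t}{4\pi t}.
\]

The inradius $\rin(t)$ of $\Omega_t$ is asymptotic to $r_t$ \cite{DPR,BBH1,GH}, and $\lambda_1(t)\le\pi^2\rin(t)^{-2}$. It was conjectured in \cite{BBH1} that this bound is sharp, in the sense that
\begin{equation}\label{conj}
\lim_{t\to\infty}\Big(\frac{\log t}{t}\Big)^2\,\E[\lambda_1(t)]=\frac{(2\pi)^4}{9},
\end{equation}
and a strong law was predicted as well. The difficulty is the lower bound, because $\Omega_t$ is connected and the walls of its holes are porous. The estimate in \cite{BBH2} gives $\E[\lambda_1(t)]\ge ct^{4/5}$. Goodman and den Hollander \cite{GH} found the asymptotics and the large deviations of the principal eigenvalue after the path is thickened to a sausage of radius $o(r_t)$ but much larger than $r_t(\log t)^{-1/3}$. Thickening seals the walls and raises the eigenvalue, so their result gives no lower bound on $\lambda_1(t)$.

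For the rigidity, it was shown in \cite{BBH2} that
\begin{equation}\label{tau}
\lim_{t\to\infty}t^2\,\E[\mathcal T(\Omega_t)]=\mathfrak t:=2\,\E\big[\cp(\tilde\beta[0,1])^{-2}\big]<\infty,
\end{equation}
where $\tilde\beta$ is a Brownian motion in $\R^3$. Again a strong law was predicted.

We prove these predictions, and go on to describe the lowest eigenvalues on the scale of their spacings, together with their eigenfunctions.

\subsection{Preliminaries}\label{s12}

The letters $c,C$ denote positive constants that may change from line to line. We put $\omega=4\pi/3$, $r(U)=(|U|/\omega)^{1/3}$ and $\Lambda_M=(-M/2,M/2)^3$. For a cube $Q$, the concentric cube with $a$ times its side is $aQ$. A \emph{cell} is a closed dyadic cube. The normalised positive ground state of the ball $B(z;r)$ is $\psi_{z,r}$. Functions in $H_0^1$ are extended by zero. Newtonian capacity is normalised by $\cp(B(0;r))=4\pi r$.

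\paragraph{Isoperimetry.}
For bounded open $U\subset\R^3$ we have \cite{PS,Ta}
\begin{equation}\label{iso}
\lambda_1(U)\ge\frac{\pi^2}{r(U)^2},\qquad \cp(U)\ge4\pi r(U),\qquad \|v_U\|_\infty\le\frac{r(U)^2}6 .
\end{equation}
By \cite[Theorem 1.4]{DMM}, there is a point $z$ such that
\begin{equation}\label{stab}
\big|U\triangle B(z;r(U))\big|^2\le C|U|^2\Big(\frac{\cp(U)}{4\pi r(U)}-1\Big).
\end{equation}

\paragraph{Local estimates.}
If $Q$ is a cube and $f\in H^1(\R^3)$ vanishes quasi-everywhere on a compact set $E\subset Q$, then Maz'ya's inequality \cite{Ma} reads
\begin{equation}\label{maz}
\int_{2Q}f^2\le\frac{C|Q|}{\cp(E)}\int_{2Q}|\nabla f|^2 .
\end{equation}
(To see this, test $\cp(E)$ with a cut-off of $1-f/\bar f$, where $\bar f$ is the mean over $2Q$, and apply Poincar\'e's inequality.)

Let $\varphi$ be an $L^2$-normalised Dirichlet eigenfunction of an open set in $\R^3$, with eigenvalue $\lambda$. Then $\|\varphi\|_\infty\le C\lambda^{3/4}$, and for bounded Lipschitz $g$,
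\begin{equation}\label{gs}
\int|\nabla(g\varphi)|^2=\lambda\int g^2\varphi^2+\int\varphi^2|\nabla g|^2 .
\end{equation}
If $\varphi\ge0$, then $-\Delta\varphi\le\lambda\varphi$ weakly on all of $\R^3$. The local maximum principle \cite[Theorem 4.1]{HL} then gives, for cubes $Q$ of side at most $2\pi\lambda^{-1/2}$,
\begin{equation}\label{lmp}
\sup_Q\varphi^{1/2}\le\frac{C_1}{|4Q|}\int_{4Q}\varphi^{1/2},
\end{equation}
with an absolute constant $C_1$.

\paragraph{Bracketing.}
Let the cubes $x_i+\Lambda_M$ tile the ambient space, and let $0<w\le M$. Then
\begin{equation}\label{ims}
\sum_i\cN\big(\lambda;\Omega\cap(x_i+\Lambda_M)\big)\le\cN(\lambda;\Omega)\le\sum_i\cN\big(\lambda+8w^{-2};\Omega\cap(x_i+\Lambda_{M+w})\big).
\end{equation}
The first inequality is Dirichlet bracketing. For the second, take $\chi_i$ supported in the enlarged cubes with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le 8w^{-2}$. Then $f\mapsto(\chi_if)_i$ is an $L^2$-isometry that raises the Rayleigh quotient by at most $8w^{-2}$.

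\paragraph{Inradius.}
In our normalisation, the estimates of \cite[Section 1.5]{GH} give
\begin{equation}\label{inr}
\begin{aligned}
\P(\rin(t)\ge xr_t)&=t^{-3(x-1)+o(1)},&&x>1,\\
\P(\rin(t)<xr_t)&\le\exp\big(-t^{3(1-x)+o(1)}\big),&&0<x<1.
\end{aligned}
\end{equation}

\paragraph{Brownian interlacements.}
The Brownian interlacement $\I^u$ at level $u>0$ \cite{Sz13} is the random closed subset of $\R^3$ with
\begin{equation}\label{void}
\P(\I^u\cap E=\emptyset)=e^{-u\cp(E)},\qquad E\text{ compact}.
\end{equation}
Inside a closed ball of radius $\rho$, it is the trace of a Poisson$(4\pi\rho u)$ number of independent Brownian motions started uniformly on the boundary sphere. We write $\I=\I^1$. By \eqref{void}, the law of $\I^u$ is translation invariant and equals that of $u^{-1}\I$, and the union of independent copies of $\I^u$ and $\I^{u'}$ is a copy of $\I^{u+u'}$. By the first inequality in \eqref{ims}, the \emph{integrated density of states}
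\begin{equation}\label{ids}
N(\lambda)=\lim_{M\to\infty}M^{-3}\,\E\big[\cN(\lambda;\Lambda_M\setminus\I)\big]
\end{equation}
exists and equals the supremum over $M$. We put $\n(R)=N(\pi^2/R^2)$, a non-increasing function of $R$.

\subsection{Main theorems}\label{s13}

The first theorem contains \eqref{conj}.

\begin{theorem}\label{t1}
\textup{(i)} Almost surely, and in $L^p$ for every $1\le p<\infty$,
\[
\lim_{t\to\infty}\Big(\frac{\log t}{t}\Big)^2\lambda_1(t)=\frac{(2\pi)^4}{9}.
\]
\textup{(ii)} For every $x>1$, $\P\big(\lambda_1(t)\le\pi^2(xr_t)^{-2}\big)=t^{-3(x-1)+o(1)}$ as $t\to\infty$.
\end{theorem}

The second theorem is our main result. Let $\varphi_j(t)$ be orthonormal eigenfunctions belonging to $\lambda_j(t)$. Let $\Gamma_1<\Gamma_2<\dots$ be the points of a rate one Poisson process on $(0,\infty)$, and let $U_1,U_2,\dots$ be uniform on $\T^3$, independent of each other and of $(\Gamma_j)$.

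\begin{theorem}\label{t2}
There is a deterministic function $b$, satisfying
\begin{equation}\label{b}
c(\log t)^{2/3}\le b(t)-3\log t\le C(\log t)^{2/3}\qquad\text{for all large }t,
\end{equation}
such that the following statements hold for every $k\in\mathbb N$ as $t\to\infty$, with suitable random points $z_1(t),\dots,z_k(t)\in\T^3$.

\noindent\textup{(i)} In distribution,
\[
\Big(4\pi^2t\,\lambda_j(t)^{-1/2}-b(t),\ z_j(t)\Big)_{j\le k}\longrightarrow\big(-\log\Gamma_j,\ U_j\big)_{j\le k}.
\]
In particular, $\P\big(4\pi^2t\lambda_1(t)^{-1/2}-b(t)\le x\big)\to\exp(-e^{-x})$ for $x\in\R$.

\noindent\textup{(ii)} For every $\varepsilon>0$, with probability tending to one,
\[
B\big(z_j(t);(1-\varepsilon)r_t\big)\subset\Omega_t,\qquad \min_\pm\big\|\varphi_j(t)\pm\psi_{z_j(t),r_t}\big\|_2\le\varepsilon,\qquad j\le k.
\]
\end{theorem}

\begin{theorem}\label{t3}
Almost surely,
\[
\lim_{t\to\infty}t^2\,\mathcal T(\Omega_t)=\mathfrak t,\qquad \lim_{t\to\infty}r_t^{-2}\|v_{\Omega_t}\|_\infty=\frac16 .
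\]
\end{theorem}

Behind Theorems \ref{t1} and \ref{t2} lies the following description of the Lifshitz tail of Brownian interlacements.

\begin{theorem}\label{t4}
\textup{(i)} For all large $R$,
\[
cR^{2/3}\le\log\n(R)+4\pi R\le CR^{2/3}.
\]
\textup{(ii)} For every $a\in\R$, $\lim_{R\to\infty}\n(R+a)/\n(R)=e^{-4\pi a}$.
\end{theorem}

\subsection{Discussion and outline}\label{s14}

The centring in Theorem \ref{t2} is $b(t)=4\pi R_t$, where $R_t=\inf\{R\colon\n(R)\le t^{-3}\}$. The bounds in \eqref{b} show that the approximation $\lambda_1(t)\approx\pi^2\rin(t)^{-2}$, which motivated \eqref{conj}, fails at second order. Indeed, \eqref{void}, Proposition \ref{comp} below and a union bound over $O(t^3)$ centres show that $4\pi t\rin(t)-3\log t$ is bounded above in probability. So, with probability tending to one, the radius $\pi\lambda_1(t)^{-1/2}$ exceeds the inradius by at least $c(\log t)^{2/3}/t$.

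The exponent $2/3$ has a simple explanation. If $\I$ avoids a ball of radius $R$, then its level at distance $\ell$ from the ball drops to about $(\ell/R)^2$. By \eqref{void}, holes at that level have size $(R/\ell)^2$. The ground state penetrates the wall until this size is comparable to $\ell$, that is, to a depth of order $R^{2/3}$. We expect $R^{-2/3}(\log\n(R)+4\pi R)$ to converge, but we do not prove this.

Our coarse-graining is in the spirit of Sznitman's enlargement of obstacles \cite{Sz98} and of the lattice animal estimates in \cite{GH}. Localisation in a ball is known for independent Bernoulli obstacles (see \cite{DFSX} and the references there). Poisson statistics for extreme eigenvalues are known for certain i.i.d.\ potentials \cite{BK}. In those models the cost of a hole is a volume, whereas here it is a capacity and the obstacles have long-range correlations. The leading term $-4\pi R$ is closely related to the work of Dembo and Okada \cite{DO} on Brownian paths of unusually small capacity. Trapping by discrete interlacements is discussed in \cite{Bo}.

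Theorem \ref{t4}(ii) plays the part that regularity of the single-site distribution plays for i.i.d.\ potentials. It comes from scale invariance. Increasing $R$ by $a$ is equivalent to sprinkling, in the sense of \cite{Sz10}, an independent interlacement at level $a/R$, and a hole survives the sprinkling essentially when no new path enters it. Comparisons between walks on tori and interlacements, and their use for Gumbel laws, can be found in \cite{TW,Be}. The comparison proved here has a purely multiplicative error, which lets us transfer events of probability $t^{-3}$.

Section \ref{sec2} contains the key proposition, which describes a hole with a low eigenvalue. Theorem \ref{t4} is proved in Section \ref{sec3}. Section \ref{sec4} compares the fracture with $\I$, and Section \ref{sec5} deduces Theorems \ref{t1}--\ref{t3}. Two estimates on the capacity of Brownian paths are deferred to the appendix.

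\section{Key proposition}\label{sec2}

In this section $A\ge4$ is fixed, $R$ is large and $R^2\le M\le R^A$. Constants may depend on $A$. Let $\ell_*$ be the power of $2$ in $[R^{3/4},2R^{3/4})$. For closed $K\subset\R^3$, let $V=V(K)$ be the union of the cells of side $\ell_*$ that meet $\Lambda_{2M}$ and miss $K$. We call $K$ \emph{regular} (for $R,M$) if
\begin{itemize}
\item[(R1)] $\cp(K\cap2Q)\ge c_0\ell/\log R$ for each cell $Q$ of side $\ell\in[1,R]$ that meets both $\Lambda_{2M}$ and $K$;
\item[(R2)] $\cp(V)\le4\pi(R+R^{4/5})$.
\end{itemize}
Here $c_0=c_1/3$, with $c_1$ from Lemma \ref{a1}.

\begin{lemma}\label{reg}
For every $u\ge1$, $\P(\I^u\text{ is not regular})\le\exp(-4\pi R-R^{4/5})$.
\end{lemma}

\begin{proof}
Fix a cell $Q$ and represent $\I^u$ by independent Brownian motions in a large ball. Take the first of them that hits $Q$, and apply the strong Markov property at the hitting time and Lemma \ref{a1} with $n=\lceil R^2\rceil$. This shows that (R1) fails at $Q$ with probability at most $e^{-R^2/8}$. There are at most $R^C$ cells to consider.

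If (R2) fails, collect cells of $V$ one at a time until their union has capacity above $4\pi(R+R^{4/5})$. By subadditivity this capacity is at most $5\pi R$. By \eqref{iso} we have therefore collected at most $C(R/\ell_*)^3\le CR^{3/4}$ cells. A union bound and \eqref{void} show that (R2) fails with probability at most $\exp(CR^{3/4}\log R-4\pi R-4\pi R^{4/5})$.
\end{proof}

\begin{proposition}\label{key}
Let $K$ be regular, $\Omega=\Lambda_M\setminus K$ and $\eta=R^{-1/140}$. Then

\noindent\textup{(i)} $\|v_\Omega\|_\infty\le(1+\eta)R^2/6$.

\noindent Suppose also that $\lambda_1(\Omega)\le\pi^2/R^2$, and let $\varphi\ge0$ be a normalised ground state. Then there are a point $z$ and a compact set $S$, depending only on $V$, with the following properties.

\noindent\textup{(ii)} $\cp(S)\le4\pi(1+3\eta)R$ and $\int_{\Omega\setminus S}\varphi^2\le R^{-20}$. For every closed $K'$ disjoint from $S$ we have $\lambda_1(\Omega\setminus K')\le\lambda_1(\Omega)+R^{-9}$.

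\noindent\textup{(iii)} $\lambda_2(\Omega)>15R^{-2}$ and $\|\varphi-\psi_{z,R}\|_2\le C\eta^{1/2}$.

\noindent\textup{(iv)} Every regular $K'\supset K$ with $\lambda_1(\Lambda_M\setminus K')\le\pi^2/R^2$ is disjoint from $B(z;(1-\eta^{1/4})R)$. In particular, this holds for $K'=K$.
\end{proposition}

\begin{proof}
We divide the proof into six steps.

\step{1} Apply \eqref{maz} and (R1) to the cubes $2Q$, where $Q$ runs over the cells of side $\ell_*$ that meet $\Lambda_M$ and $K$. Summing gives
\begin{equation}\label{poi}
\mu\int_{\Omega\setminus V}f^2\le\int|\nabla f|^2,\qquad f\in H_0^1(\Omega),\qquad \mu=\frac{c}{\ell_*^2\log R}.
\end{equation}
By (R2) and \eqref{iso} we also have $|V|\le\omega(R+R^{4/5})^3$.

Let $v=v_\Omega$, $\theta=R^{7/4}$ and $f=(v-s)_+\wedge\theta$ with $s\ge0$. Then $\int|\nabla f|^2=\int f\le\theta|\{v>s\}|$, so \eqref{poi} yields
\[
|\{v>s+\theta\}|\le|V|+(\mu\theta)^{-1}|\{v>s\}|\le|V|+R^{-1/5}|\{v>s\}|.
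\]
Start from $|\Omega|\le R^{3A}$ and iterate $k=\lceil15A\rceil$ times, to get $r(\{v>k\theta\})\le R(1+CR^{-1/5})$. Since $(v-k\theta)_+$ is the torsion function of $\{v>k\theta\}$, part (i) follows from \eqref{iso}.

\step{2} From now on $\lambda_1(\Omega)\le\pi^2/R^2$. By \eqref{poi}, $\int_{\Omega\setminus V}\varphi^2\le\epsilon^2:=CR^{-1/2}\log R$. With $\theta=\epsilon^{2/3}R^{-3/2}$ we obtain
\[
|\{\varphi>\theta\}|\le|V|+\epsilon^{2/3}R^3,\qquad \|\varphi\wedge\theta\|_2\le\theta|V|^{1/2}+\epsilon\le C\epsilon^{2/3}.
\]
The test function $(\varphi-\theta)_+$ shows that $\lambda_1(\{\varphi>\theta\})\le\pi^2R^{-2}(1+C\epsilon^{2/3})$. Since $\epsilon^{2/3}=o(\eta^{20})$, \eqref{iso} gives
\begin{equation}\label{vol}
|V|\ge\omega R^3(1-\eta^{20}).
\end{equation}
As $\cp(V)\le4\pi R(1+\eta^{20})$, inequality \eqref{stab} applied to the interior of $V$ provides a point $z$ with
\begin{equation}\label{asym}
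|V\triangle B(z;R)|\le C\eta^{10}R^3 .
\end{equation}
Nothing else about $z$ will be used.

\step{3} By \eqref{asym} there is an $r\in[(1-\eta^5)R,R]$ such that $V$ contains all but a fraction $C\eta^5$ of the sphere $\partial B(z;r)$. Let $h_V$ and $h_r$ be the equilibrium potentials of $V$ and $\bar B(z;r)$. The equilibrium measure $\mu_r$ of the ball is uniform on the sphere, so
\[
\int|\nabla(h_V-h_r)|^2=\cp(V)+4\pi r-2\int h_V\,d\mu_r\le C\eta^5R .
\]
Let $W$ be the union of the cells of $V$ that miss $B(z;(1+\eta)R)$. On $W$ we have $h_V-h_r\ge\eta/2$, and hence $\cp(W)\le C\eta^3R$.

Put $s=\ell_*\log^2R$. Let $S$ and $W^+$ be the closed $2s$-neighbourhoods of $V$ and $W$. The set $W^+$ is covered by $C\log^6R$ translates of $W$, and $s=o(\eta R)$. Therefore
\begin{equation}\label{Wp}
\cp(W^+)\le\eta^2R,\qquad S\subset B'\cup W^+,\qquad B':=B(z;(1+2\eta)R).
\end{equation}
This proves the bound on $\cp(S)$.

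\step{4} Next comes an estimate of Agmon type \cite{Ag}. Let $\phi$ be any normalised eigenfunction of $\Omega$ with eigenvalue $\lambda\le15R^{-2}$. Put $d=\operatorname{dist}(\cdot,V)$, $\alpha=\mu^{1/2}/2$ and $g=e^{\alpha d}-1$. The function $g\phi$ vanishes on $V$, and $|\nabla g|\le\alpha(g+1)$. By \eqref{poi} and \eqref{gs},
\[
\mu\|g\phi\|_2^2\le\lambda\|g\phi\|_2^2+2\alpha^2\big(\|g\phi\|_2^2+1\big).
\]
Since $\lambda\le\mu/4$, we get $\|g\phi\|_2^2\le2$. Since $\alpha s\ge c\log^{3/2}R$, it follows that
\begin{equation}\label{dec}
\int_{\{d\ge s\}}\phi^2\le R^{-20}.
\end{equation}
Let $0\le\chi_1\le1$ equal $1$ on $\{d\le s\}$ and $0$ on $\{d\ge3s/2\}$, with $|\nabla\chi_1|\le1$. If $K'$ misses $S$, then $\chi_1\varphi\in H_0^1(\Omega\setminus K')$. By \eqref{gs} and \eqref{dec}, its Rayleigh quotient is at most $\lambda_1(\Omega)+R^{-9}$. This completes the proof of (ii).

\step{5} By \eqref{Wp} there is a smooth compactly supported $w$ with $0\le w\le1$, $w=1$ on $W^+$ and $\int|\nabla w|^2\le2\eta^2R$. Put $\chi=\chi_1(1-w)$. For $\phi$ as in Step 4 we have $\chi\phi\in H_0^1(B')$. From $\|\phi\|_\infty\le CR^{-3/2}$, \eqref{dec} and Sobolev's inequality we get
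\[
\|(1-\chi)\phi\|_2\le R^{-10}+\|\phi\|_3\|w\|_6\le C\eta,\qquad \int\phi^2|\nabla\chi|^2\le C\eta^2R^{-2}.
\]
Write $\|f\|_*^2=\|f\|_2^2+R^2\|\nabla f\|_2^2$. Then \eqref{gs} with $g=1-\chi$ gives
\begin{equation}\label{cut}
\|\phi-\chi\phi\|_*\le C\eta .
\end{equation}
If $\lambda_2(\Omega)\le15R^{-2}$, then \eqref{cut} applies to two orthonormal eigenfunctions, and min-max gives $\lambda_2(B')\le(15+C\eta)R^{-2}$. This is impossible, because the second eigenvalue of the unit ball is $20.19\ldots>2\pi^2$.

Now let $\psi$ be the ground state of $B'$, and write $\chi\varphi=a\psi+f$ with $f\perp\psi$. Here $a\ge0$. By \eqref{cut} and $\lambda_2(B')>2\lambda_1(B')$,
\[
\tfrac12\|\nabla f\|_2^2\le\|\nabla(\chi\varphi)\|_2^2-\lambda_1(B')\|\chi\varphi\|_2^2\le C\eta R^{-2}.
\]
Hence $\|f\|_*^2\le C\eta$ and $|a-1|\le C\eta$, so that
\begin{equation}\label{H1}
\|\varphi-\psi\|_*\le C\eta^{1/2}.
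\end{equation}
As $\|\psi-\psi_{z,R}\|_2\le C\eta$, part (iii) follows.

\step{6} Suppose that $K$ contains a point $y\in B(z;(1-\eta^{1/4})R)$. By \eqref{H1}, $B'$ meets $\Lambda_M$, so $y\in\Lambda_{2M}$. Take a cell $Q\ni y$ with side between $\eta^{1/4}R/20$ and $\eta^{1/4}R/10$. On $2Q$ we have $\psi\ge c\eta^{1/4}R^{-3/2}$, while $\varphi=0$ quasi-everywhere on $K$. Testing the capacity with a multiple of $\psi-\varphi$ and using \eqref{H1}, we find
\[
\cp(K\cap2Q)\le C\eta^{-1/2}R^3\,\|\nabla(\psi-\varphi)\|_2^2\le C\eta^{1/2}R .
\]
This contradicts (R1), and proves (iv) for $K'=K$.

For general $K'$, the set $V(K')$ is contained in $V$ and satisfies \eqref{vol}. It therefore satisfies \eqref{asym} with the same $z$ and a larger constant. So Steps 3--6 apply to $K'$ with this $z$.
\end{proof}

\section{Proof of Theorem \ref{t4}}\label{sec3}

\subsection{Reduction to a cube}

Put $p(R,M)=\P\big(\lambda_1(\Lambda_M\setminus\I)\le\pi^2/R^2\big)$, and let $R^3/2\le M\le4R^3$. Vacating a ball of radius $R$ shows that $p(R,M)\ge e^{-4\pi R}$. So Lemma \ref{reg} gives
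\begin{equation}\label{negl}
\P(\I^u\text{ is not regular})\le e^{-R^{4/5}}p(R,M),\qquad u\ge1 .
\end{equation}
The count $\cN(\pi^2/R^2;\Lambda_M\setminus\I)$ never exceeds $M^3$, and by Proposition \ref{key}(iii) it is at most $1$ when $\I$ is regular. Its expectation is therefore $(1+o(1))p(R,M)$. Use \eqref{ims} with $w=R^2$ and with $M-w$ in place of $M$. Since $\pi^2(R+R^{-1})^{-2}+8R^{-4}\le\pi^2R^{-2}$, we obtain, uniformly in $M$,
\begin{equation}\label{sand}
(1-o(1))\,\n(R+R^{-1})\le M^{-3}p(R,M)\le\n(R).
\end{equation}

\subsection{Proof of Theorem \ref{t4}(i): lower bound}

Let $r$ be large and $\ell=\delta r^{2/3}$, with $\delta>0$ a small constant. Put $B=\bar B(0;r)$. Cover $\bar B(0;r+\ell)\setminus B$ by at most $C(r/\ell)^2$ closed balls $D_i$ of radius $2\ell$ centred on $\partial B$. Let $\chi_i$ be a cut-off function that equals $1$ on $D_i$, vanishes outside the doubled ball and satisfies $|\nabla\chi_i|\le1/\ell$.

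Let $h$ be the equilibrium potential of $B$. The function $h+(1-h)\chi_i$ equals $1$ on $B\cup D_i$. Its second summand vanishes on $B$, so it is orthogonal to $h$ in the Dirichlet inner product, and it has gradient $O(1/r)$. By \eqref{void},
\[
\P(\I\cap D_i\ne\emptyset\mid\I\cap B=\emptyset)\le\cp(B\cup D_i)-\cp(B)\le C\ell^3r^{-2}.
\]
By Markov's inequality, with probability at least $\frac12e^{-4\pi r}$ the set $\I$ misses $B$ and hits at most $C\ell$ of the $D_i$.

On this event let $g$ be the minimum of $1-\chi_i$ over the balls that are hit, and let $\psi=\psi_{0,r+\ell}$. Then $g\psi\in H^1_0(B(0;r+\ell)\setminus\I)$. The set $\{g\neq1\}$ has volume at most $C\ell^4$, and $\psi\le C\ell r^{-5/2}$ on it. By \eqref{gs}, the Rayleigh quotient of $g\psi$ is at most
\[
\frac{\pi^2}{(r+\ell)^2}+\frac{C\ell^4}{r^5}=\frac{\pi^2}{(r+\ell)^2}+\frac{C\delta^3\ell}{r^3}\le\frac{\pi^2}{(r+\ell/2)^2},
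\]
provided $\delta$ is small. With $R=r+\ell/2$, the supremum form of \eqref{ids} gives $\n(R)\ge\frac12(3R)^{-3}e^{-4\pi r}\ge\exp(-4\pi R+cR^{2/3})$. \qed

\subsection{Proof of Theorem \ref{t4}(i): upper bound}

By \eqref{sand} it suffices to bound $p(R,M)$ for $M=R^3$. We describe the hole by a connected family of cells of varying sizes, chosen so that the entropy of the description is paid for by the volume of the hole. There are five steps.

\step{1} Let $L$ be a large constant and let $\ell$ be the power of $2$ in $[LR^{2/3},2LR^{2/3})$. Put $\theta=\ell/R$ and $m=R^2/\ell^2$. The constants below do not depend on $L$, as long as $R$ is large in terms of $L$.

Call a cell $Z$ of side $\ell$ \emph{blocked} if $\cp(\I\cap2Z)\ge c_2\ell$, with $c_2$ from Lemma \ref{a2}. Let $\mathcal G$ be the event that $\I$ is regular and that every cell of side in $[2R,4R)$ meeting $\Lambda_M$ contains a blocked cell. A cube $Q$ of side $2R$ has $r(Q)>1.2R$. So Lemmas \ref{reg} and \ref{a2} give $\P(\mathcal G^c)\le e^{-4\pi R}$.

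In Steps 1--4 we assume that $\mathcal G$ holds and that $\Omega=\Lambda_M\setminus\I$ has $\lambda:=\lambda_1(\Omega)\le\pi^2/R^2$. Let $\phi=R^{3/2}\varphi$, with $\varphi$ the ground state. By Proposition \ref{key}(ii) and \eqref{iso},
\begin{equation}\label{apr}
\|\phi\|_1\le CR^3,\qquad|\{\phi>\theta\}|\le\tfrac54\omega R^3 .
\end{equation}
For $h>0$ we have $\|(\phi-h)_+\|_2^2\ge R^3-2h\|\phi\|_1\ge R^3(1-Ch)$. Use $(\phi-h)_+$ as a test function. By \eqref{iso}, for small $h$ some connected component of $\{\phi>h\}$ has volume at least $\omega R^3(1-Ch)$.

Let $\mathcal C$ be such a component for $h=\theta$. If $h\ge\theta$ and $Ch\le\frac13$, then \eqref{apr} forces the large component of $\{\phi>h\}$ to lie in $\mathcal C$. After enlarging $C$, we therefore have
\begin{equation}\label{lev}
|\mathcal C\cap\{\phi>h\}|\ge\omega R^3(1-Ch)\qquad\text{for all }h\ge\theta .
\end{equation}

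\step{2} Call a cell $Q$ of side at least $\ell$ \emph{admissible} if its side is $\ell$ or if $3Q$ meets no blocked cell. Admissibility passes to subcells of side at least $\ell$. The \emph{tiles} are the maximal admissible cells that meet $\Lambda_M$. They cover $\Lambda_M$ and have disjoint interiors, and on $\mathcal G$ their sides are less than $2R$. A tile that contains a blocked cell is equal to that cell.

If two tiles $Q,Q'$ touch, then their sides differ by at most a factor $2$. Otherwise the parent $P'$ of the smaller tile $Q'$ would satisfy $3P'\subset3Q$, and would be admissible.

The parent $P$ of a tile $Q$ is not admissible, so a blocked cell meets $3P\subset7Q$. Consequently
\begin{equation}\label{tile}
\cp(\I\cap10Q)\ge c_2\ell\qquad\text{for every tile }Q .
\end{equation}

\step{3} We claim that for every $h>0$ and every side length $\ell'$,
\begin{equation}\label{cnt}
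\#\{\text{tiles }Q\text{ of side }\ell'\text{ with }\sup\nolimits_Q\phi>h\}\le\frac{CR}{h\ell}.
\end{equation}
Put $h'=h/(4C_1)^2$ and $G=(\phi^{1/4}-h'^{1/4})_+\in H_0^1(\Omega)$. We have $\phi^{1/2}\le2G^2+2h'^{1/2}$. So \eqref{lmp} shows that each tile counted in \eqref{cnt} satisfies $\int_{4Q}G^2\ge ch^{1/2}|Q|$. By \eqref{maz} and \eqref{tile}, it also satisfies
\[
\int_{20Q}|\nabla G|^2\ge ch^{1/2}\ell .
\]
Now test the eigenvalue equation with $H(\phi)$, where $H(s)=\int_{h'}^{s\vee h'}\sigma^{-3/2}d\sigma\le2h'^{-1/2}$. By \eqref{apr},
\[
16\int|\nabla G|^2=\int_{\{\phi>h'\}}\phi^{-3/2}|\nabla\phi|^2=\lambda\int\phi H(\phi)\le CRh^{-1/2}.
\]
For fixed $\ell'$ the cubes $20Q$ have bounded overlap, and \eqref{cnt} follows.

\step{4} Let $\mathcal W$ be the family of tiles that meet $\mathcal C$, and let $n$ be its cardinality. Write its total volume as $\omega R^3+e\ell^3$. Since $R^3\theta=m\ell^3$, \eqref{lev} gives $e\ge-Cm$. By \eqref{cnt} with $h=\theta$, the family contains at most $Cm$ tiles of each side length. Hence $n\le Cm\log R$, and at most $Cm$ members of $\mathcal W$ are blocked.

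Consider the members of side $2^j\ell$. By \eqref{cnt}, at most $Cm2^{-j}$ of them meet $\{\phi>2^j\theta\}$. By \eqref{lev}, the others have total volume at most $(e+C2^jm)\ell^3$, so there are at most $8^{-j}(e_++C2^jm)$ of them. Summation over $j\ge0$ gives $n\le2e+Cm$.

Let $U$ be the union of the members of $\mathcal W$ that are not blocked cells. Then $U$ contains no blocked cell, and $|U|\ge\omega R^3+(n/2-Cm)\ell^3$. Since $n\ell^3$ and $m\ell^3$ are $o(R^3)$, we get
\begin{equation}\label{rU}
r(U)\ge R+cn\ell^3R^{-2}-C\ell\ge R+cL^3n-C\ell .
\end{equation}

\step{5} Join two cells by an edge if they touch and their sides differ by at most a factor $2$. This graph has bounded degree. Since $\mathcal C$ is connected, $\mathcal W$ is connected in it, and $\mathcal W$ contains one of at most $R^9$ prescribed cells. For given $n$ there are therefore at most $R^9e^{Cn}$ possible pairs $(\mathcal W,U)$. Sum the bound of Lemma \ref{a2} over the pairs that satisfy \eqref{rU}, to get
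\[
p(R,M)\le\P(\mathcal G^c)+R^9e^{-4\pi R+C\ell}\sum_{n\ge1}e^{Cn-4\pi cL^3n}.
\]
Fix $L$ so large that the series converges. Then $p(R,M)\le\exp(-4\pi R+C'R^{2/3})$. \qed

\subsection{Proof of Theorem \ref{t4}(ii)}

Fix $a>0$, and put $M=R^3$ and $u=1+a/R$. Write $\I^u=\I\cup\I'$, where $\I'$ is an independent interlacement at level $a/R$. By scaling, $\lambda_1(\Lambda_M\setminus\I^u)$ has the law of $u^2\lambda_1(\Lambda_{uM}\setminus\I)$.

Suppose that $\I$ and $\I^u$ are regular and that $\lambda_1(\Lambda_M\setminus\I^u)\le\pi^2/R^2$. Then the same bound holds for $\I$. By Proposition \ref{key}(iv), $\I'$ misses a ball of radius $(1-\eta^{1/4})R$ that is determined by $\I$. By \eqref{void} and \eqref{negl},
\begin{equation}\label{up}
p(R+a,uM)\le(e^{-4\pi a}+o(1))\,p(R,M).
\end{equation}

Conversely, suppose that $\I$ is regular with $\lambda_1(\Lambda_M\setminus\I)\le\pi^2/R^2$, and that $\I'$ misses the set $S$ of Proposition \ref{key}(ii). Then $\lambda_1(\Lambda_M\setminus\I^u)\le\pi^2R^{-2}+R^{-9}$. Given $\I$, the set $S$ is missed with probability at least $e^{-4\pi a(1+3\eta)}$. Hence
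\begin{equation}\label{lo}
p(R+a-R^{-1},uM)\ge(e^{-4\pi a}-o(1))\,p(R,M).
\end{equation}

Combine \eqref{up} and \eqref{lo} with \eqref{sand} and the monotonicity of $\n$. For $0<a'<a<a''$ we obtain
\[
\limsup_{R\to\infty}\frac{\n(R+a'')}{\n(R)}\le e^{-4\pi a}\le\liminf_{R\to\infty}\frac{\n(R+a')}{\n(R)}.
\]
Since $a$ is arbitrary, the claim follows for positive shifts. Taking reciprocals gives it for negative shifts. \qed

\section{Comparison of the fracture with interlacements}\label{sec4}

Magnify the torus to $\T_t=\R^3/t\mathbb Z^3$. The process $X(s)=t\beta(s/t^2)$ is a stationary Brownian motion on $\T_t$, and the fracture becomes $K_t=X[0,t^3]$. We identify balls and cubes of polylogarithmic size in $\T_t$ with subsets of $\R^3$.

A measurable family $F$ of closed sets is \emph{decreasing} if $K\in F$ and $K'\subset K$ imply $K'\in F$. Examples are $\{K\colon\lambda_j(\Lambda\setminus K)\le\lambda\}$ and $\{K\colon v_{\Lambda\setminus K}(y)>s\}$.

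\begin{proposition}\label{comp}
Fix $k$ and $A$, and let $\log t\le\rho\le(\log t)^A$. Let $y_1,\dots,y_k\in\T_t$ be at mutual distance at least $\rho^3$. Let $F_1,\dots,F_k$ be decreasing families, with membership determined by the intersection with $\bar B(0;\rho)$. Then, uniformly in all these choices,
\[
\P\big(K_t-y_i\in F_i\text{ for all }i\le k\big)=\big(1+O(\rho^{-1})\big)\prod_{i\le k}\P(\I\in F_i).
\]
\end{proposition}

\begin{proof}
Put $D_i=\bar B(y_i;\rho)$ and $D=\bigcup_iD_i$. The \emph{trace} of a path is its intersection with $D$. Let $F$ be the decreasing family of sets $K$ with $K-y_i\in F_i$ for all $i$.

Divide $[0,t^3]$ into $m=\lceil t^{1/2}\rceil$ equal periods. Each period consists of a \emph{block} of length $T$ followed by a \emph{gap} of length $g=t^2\log^3t$. At times $s\ge g/2$ the heat kernel of $\T_t$ is $t^{-3}(1+O(e^{-\log^3t}))$. So the joint law of the blocks has density $1+O(t^{-1})$ with respect to the law of $m$ independent stationary blocks. The argument has three steps.

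\step{1} We first study one block, lifted to $\R^3$. A Brownian motion at distance $d>\rho$ from the centre of a ball of radius $\rho$ hits the ball by time $s$ with probability $(\rho/d)\operatorname{erfc}((d-\rho)/2\sqrt s)$. This has two consequences.

First, take any family of lifts of the $D_i$ whose centres are at distance at least $d\ge2\rho$ from the starting point. Summation over the lattice shows that, for $s\ge t^2$, the expected number of them hit by time $s$ is at most
\begin{equation}\label{hit}
C\rho\,(d^{-1}+st^{-3}).
\end{equation}
Second, let $\mathbb Q=t^{-3}\int_{\R^3}dy\,\P_y$, where $\P_y$ is the law of Brownian motion in $\R^3$ started at $y$. Let $\tau_i$ be the hitting time of one fixed lift of $D_i$. Integration gives
\begin{equation}\label{saus}
\mathbb Q(\tau_i\le s)=t^{-3}\big(4\pi\rho s+8\sqrt\pi\rho^2\sqrt s+\omega\rho^3\big).
\end{equation}

Let $H$ be the total number of lifts hit by a stationary block. By periodicity, $\E[H]=\sum_i\mathbb Q(\tau_i\le T)\le C\rho/m$. The strong Markov property and \eqref{hit} give
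\[
m\E[H(H-1)]\le C\rho\cdot\rho\,(\rho^{-3}+Tt^{-3})\le C/\rho .
\]
Consider the law of the trace restricted to $\{H\ge1\}$, and the sum over $i$ of the $\mathbb Q$-laws of the trace in the fixed lift of $D_i$ restricted to $\{\tau_i\le T\}$. By periodicity, both measures consist of the same contribution from $\{H=1\}$ and a remainder of mass at most $\E[H(H-1)]$.

Under $\mathbb Q$, on $\{0<\tau_i\le T\}$, rotation invariance shows that the path after $\tau_i$ is a Brownian motion started uniformly on the sphere. Its trace in the ball up to time $T$ equals its complete trace, unless $\tau_i>T-t^2$ or the path visits the ball after time $\tau_i+t^2$. The latter has conditional probability $O(\rho/t)$. By \eqref{saus}, these two exceptions and the event $\{\tau_i=0\}$ have mass $O(t^{-1/3}/m)$, and $m\mathbb Q(\tau_i\le T)=4\pi\rho+O(t^{-1/3})$.

Let $\nu_i$ be $4\pi\rho$ times the law of the complete trace in $D_i$ of a Brownian motion in $\R^3$ started uniformly on $\partial D_i$, and put $\nu=\sum_i\nu_i$. Call a block \emph{remote} if both its endpoints are at distance at least $t^{3/4}$ from all the $y_i$. A block fails to be remote with probability $O(t^{-3/4})$. Let $\nu'$ be $m$ times the law of the trace, restricted to remote blocks with non-empty trace. The estimates above show that
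\begin{equation}\label{tv}
\|\nu'-\nu\|_{\rm TV}\le C/\rho .
\end{equation}

\step{2} Let $\nu^*=\nu\wedge\nu'$, and let $\alpha\le C\rho$ be its mass. Using extra randomness, assign each block one of three types.
\begin{itemize}
\item Type I: remote, with empty trace.
\item Type II: remote, with non-empty trace $\kappa$, and selected with probability $(d\nu^*/d\nu')(\kappa)$. This type has probability $\alpha/m$, and its trace has law $\nu^*/\alpha$.
\item Type III: all other blocks. By \eqref{tv}, this type has probability $\epsilon/m$ with $\epsilon=O(1/\rho)$.
\end{itemize}
Let $q_j$ be the probability that the union of $j$ independent traces with law $\nu^*/\alpha$ belongs to $F$. The sequence $(q_j)$ is non-increasing. For independent blocks, the probability that the union of the type II traces lies in $F$ is $\Sigma(0)$, where
\[
\Sigma(x)=\sum_j\binom mj\Big(\frac\alpha m\Big)^j\Big(1-\frac{\alpha+x}m\Big)^{m-j}q_j .
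\]
The probability that this happens and that there is no block of type III is $\Sigma(\epsilon)$.

We compare both with $\Pi=\sum_je^{-\alpha}\alpha^jq_j/j!$. For $j\le\rho^2$, the coefficients of $q_j$ in the three sums agree up to a factor $1+O(1/\rho)$. In each sum, the coefficients with $j>\rho^2$ add up to $O(1/\rho)$, by Markov's inequality. Since $(q_j)$ is non-increasing, these terms make a \emph{relative} contribution $O(1/\rho)$. Thus both $\Sigma(0)$ and $\Sigma(\epsilon)$ are $(1+O(1/\rho))\Pi$.

The number $\Pi$ is the probability of $F$ for a Poisson cloud of traces with intensity $\nu^*$. A cloud with intensity $\nu$ is obtained by adding an independent cloud, which is empty with probability $1-O(1/\rho)$. For intensity $\nu$, the probability of $F$ is $\prod_i\P(\I\in F_i)$. As $F$ is decreasing, this product lies between $(1-O(1/\rho))\Pi$ and $\Pi$.

\step{3} Since $F$ is decreasing, $\P(K_t\in F)\le(1+O(t^{-1}))\Sigma(0)$. For the lower bound, condition on the blocks and their types, and suppose that none is of type III. Every gap but the last is then a bridge between points at distance at least $t^{3/4}$ from the $y_i$. Each half of such a bridge, read from its endpoint, has density at most $2$ with respect to Brownian motion. The last gap is a free Brownian motion. By \eqref{hit}, the conditional probability that some gap meets $D$ is at most $Cm\rho(t^{-3/4}+gt^{-3})=O(1/\rho)$. Hence $\P(K_t\in F)\ge(1-O(1/\rho))\Sigma(\epsilon)$.
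\end{proof}

\begin{lemma}\label{regT}
Let $c\log t\le R\le C\log t$ and $R^2\le M\le R^A$. For every $y\in\T_t$, the periodic lift of $K_t-y$ fails to be regular with probability at most $C\exp(-4\pi R-R^{4/5})$.
\end{lemma}

\begin{proof}
The failure of (R2) is a decreasing event, so it is covered by Lemma \ref{reg} and Proposition \ref{comp}.

For (R1), suppose that $K_t$ meets a cell $Q$ of side $\ell\le R$. Extend $X$ to a stationary process indexed by $\R$. Follow it forwards from its first visit to $Q$ during $[0,t^3]$, and backwards from its last, in each case until it has moved a distance $\ell/2$. By Lemma \ref{a1} and reversibility, the probability that $Q$ is hit and one of these two pieces has capacity below $c_0\ell/\log R$ is at most $2e^{-R^2/8}$. At least one of the pieces lies in the time interval $[0,t^3]$, unless $K_t$ has diameter at most $3R$. The latter event has probability at most $Ce^{-ct^3/R^2}$. Now sum over the cells.
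\end{proof}

\section{Proofs of Theorems \ref{t1}, \ref{t2} and \ref{t3}}\label{sec5}

Write $\hat\Omega=\T_t\setminus K_t$, so that $\lambda_j(t)=t^2\lambda_j(\hat\Omega)$. Let $c\log t\le R\le C\log t$, and tile $\T_t$ by cubes $x_i+\Lambda_M$ with $R^3/2\le M\le4R^3$. Apply \eqref{ims} with $w=R^2$, then Proposition \ref{comp} to each of the events $\{\cN\ge j\}$ in each enlarged cube, and finally the supremum form of \eqref{ids}. This gives
\begin{equation}\label{first}
\E\big[\cN(\pi^2/R^2;\hat\Omega)\big]\le(1+o(1))\,t^3\,\n(R-R^{-1}).
\end{equation}

\subsection{Proof of Theorem \ref{t1}}

Take $R=xtr_t$ with $x>1$. By \eqref{first} and Theorem \ref{t4}(i),
\[
\P\big(\lambda_1(t)\le\pi^2(xr_t)^{-2}\big)\le t^{-3(x-1)+o(1)}.
\]
The matching lower bound follows from \eqref{inr} and $\lambda_1(t)\le\pi^2\rin(t)^{-2}$. This proves (ii).

By (ii) and the second line of \eqref{inr}, the probability that $r_t^2\lambda_1(t)$ differs from $\pi^2$ by more than a fixed amount is summable along $t=(1+\varepsilon)^k$, $k\in\mathbb N$. Since $t\mapsto\lambda_1(t)$ is non-decreasing and $\varepsilon>0$ is arbitrary, $r_t^2\lambda_1(t)\to\pi^2$ almost surely. This is the limit in (i).

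For convergence in $L^p$, let $0=\sigma_0<\sigma_1<\dots$ be the successive times at which $\beta$ has moved a distance $\epsilon$. If $\rin(t)<\epsilon$, then the balls $B(\beta(\sigma_i);2\epsilon)$ with $\sigma_i\le t$ cover $\T^3$. So $\sigma_m\le t$ for $m=\lfloor c\epsilon^{-3}\rfloor$. For $\epsilon\le c'/t$ with $c'$ small, it follows that
\[
\P(\rin(t)<\epsilon)\le e^{t/\epsilon^2}\,\E\big[e^{-\sigma_1/\epsilon^2}\big]^m\le Ce^{-c\epsilon^{-3}} .
\]
Thus every moment of $\lambda_1(t)$ grows at most polynomially in $t$. By \eqref{inr} and the Cauchy--Schwarz inequality, the event $\{\rin(t)<r_t/2\}$ contributes $o(1)$ to every moment of $r_t^2\lambda_1(t)$. Off this event, $r_t^2\lambda_1(t)\le4\pi^2$. \qed

\subsection{Proof of Theorem \ref{t2}}

The proof has four steps.

\step{1} Let $R_t=\inf\{R\colon\n(R)\le t^{-3}\}$ and $b(t)=4\pi R_t$. By Theorem \ref{t4}(ii) and monotonicity,
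\begin{equation}\label{Rt}
\lim_{t\to\infty}t^3\,\n(R_t+a)=e^{-4\pi a},\qquad a\in\R .
\end{equation}
Together with Theorem \ref{t4}(i), this gives \eqref{b}.

Tile $\T_t$ as above with $M\in[R_t^3,2R_t^3]$. Put
\[
\hat\Omega_i=(x_i+\Lambda_M)\setminus K_t,\qquad Y_i=\pi\lambda_1(\hat\Omega_i)^{-1/2}-R_t .
\]
By Proposition \ref{comp}, \eqref{sand} and \eqref{Rt},
\begin{equation}\label{one}
\P(Y_i\ge a)=(1+o(1))\,(M/t)^3e^{-4\pi a}.
\end{equation}

\step{2} We claim that $\sum_i\delta_{(x_i/t,\,Y_i)}$ converges on $\T^3\times(-\infty,\infty]$ to a Poisson process with intensity $dz\otimes4\pi e^{-4\pi a}da$. By the method of factorial moments, it suffices to show that, for boxes $E_1,\dots,E_k\subset\T^3$ and $a_1,\dots,a_k\in\R$,
\begin{equation}\label{fm}
\sum_{\substack{i_1,\dots,i_k\text{ distinct}\\x_{i_l}/t\in E_l}}\P\big(Y_{i_l}\ge a_l\text{ for all }l\big)\longrightarrow\prod_{l\le k}|E_l|\,e^{-4\pi a_l}.
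\end{equation}

Put $\rho_0=(\log t)^4$ and $\rho_{j+1}=\rho_j^4$. For each tuple, take the least $j\le k^2$ such that no distance between two of the $x_{i_l}$ lies in $(\rho_j,\rho_{j+1})$. Being within distance $\rho_j$ is then an equivalence relation on these points, and we call its classes \emph{clusters}. The cubes of a cluster lie in a cube $\Lambda$ of side $4\rho_j$ centred at one of its points. Proposition \ref{comp} applies to these centres with $\rho=4\rho_j$.

The tuples whose clusters are all singletons form a fraction $1-o(1)$ of all tuples. By Proposition \ref{comp} and \eqref{one}, their contribution tends to the right-hand side of \eqref{fm}.

If a cluster has at least two points, then the event in \eqref{fm} implies $\lambda_2(\Lambda\setminus K_t)\le\pi^2/R^2$, where $R=R_t+\min_la_l$. This is a decreasing event. By Proposition \ref{key}(iii), Lemma \ref{reg} and $4\pi R_t\ge3\log t$, its probability for $\I$ is at most $Ct^{-3}e^{-R^{4/5}}$. So a tuple with $q<k$ clusters has probability at most $t^{-3q}(\log t)^Ce^{-R^{4/5}}$. There are at most $t^{3q}(\log t)^C$ such tuples, and their total contribution tends to zero. This proves \eqref{fm}.

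\step{3} Let $i(j)$ be the index of the $j$th largest $Y_i$. By \eqref{ims},
\[
\#\{i\colon Y_i\ge a\}\le\cN\big(\pi^2(R_t+a)^{-2};\hat\Omega\big).
\]
By \eqref{first}, \eqref{Rt} and \eqref{one}, the expectations of both sides tend to $e^{-4\pi a}$. The two integers are therefore equal with probability tending to one. Apply this to the points $a$ of an arbitrarily fine finite grid, and use that $Y_{i(j)}$ is tight. We get
\begin{equation}\label{match}
\pi\lambda_j(\hat\Omega)^{-1/2}-R_t-Y_{i(j)}\longrightarrow0\quad\text{in probability}.
\end{equation}
Multiplying by $4\pi$ and using Step 2, we obtain (i) with $x_{i(j)}/t$ in place of $z_j(t)$.

\step{4} Abbreviate $\hat\lambda_j=\lambda_j(\hat\Omega)$, and let $\hat\varphi_j$ be the corresponding normalised eigenfunctions. Let $f_j$ be the normalised ground state of $\hat\Omega_{i(j)}$, with eigenvalue $\mu_j$. The $f_j$ are orthonormal elements of $H_0^1(\hat\Omega)$. By \eqref{match}, $R_t^3(\mu_j-\hat\lambda_j)\to0$ in probability. By Step 3, each $R_t^3(\hat\lambda_{j+1}-\hat\lambda_j)$ converges in distribution to a strictly positive finite limit.

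Write $f_j=\sum_l\gamma_l\hat\varphi_l$. Then
\[
(\hat\lambda_{j+1}-\hat\lambda_j)\sum_{l>j}\gamma_l^2\le\mu_j-\hat\lambda_j+(\hat\lambda_j-\hat\lambda_1)\sum_{l<j}\gamma_l^2 .
\]
For $l<j$ we have $|\gamma_l|\le\min_\pm\|\hat\varphi_l\pm f_l\|_2$, because $f_j\perp f_l$. Induction on $j$ now shows that $\min_\pm\|\hat\varphi_j\pm f_j\|_2\to0$ in probability.

Fix $a$ and put $R=R_t+a$. By Lemma \ref{regT}, with probability tending to one all the sets $K_t-x_i$ are regular. On this event, if $Y_{i(k)}\ge a$, Proposition \ref{key}(iii) and (iv) provide points $\hat z_j$ within distance $CM$ of $x_{i(j)}$ such that
\[
\|f_j-\psi_{\hat z_j,R}\|_2=o(1),\qquad B(\hat z_j;(1-o(1))R)\subset\hat\Omega,\qquad j\le k .
\]
Let $a\to-\infty$ sufficiently slowly with $t$, so that these statements hold with probability tending to one and $R/(tr_t)\to1$. Then $z_j(t)=\hat z_j/t$ satisfies (i) and (ii). \qed

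\subsection{Proof of Theorem \ref{t3}}

Fix $x>1$, and put $R=xtr_t$ and $M=R^3$. Choose $O(t^3)$ centres such that each ball $B(y;M/4)\subset\T_t$ lies in the cube of side $M$ around one of them. By Lemma \ref{regT}, with probability at least $1-Ct^{3-3x}$ the set $K_t$ is regular around every centre. Call this event $\mathcal G$.

Put $v=v_{\hat\Omega}$ and $w(y)=v_{B(y;M/4)\setminus K_t}(y)$. On $\mathcal G$, Proposition \ref{key}(i) bounds the torsion function of $B(y;M/4)\setminus K_t$ by $(1+\eta)R^2/6$. By Markov's inequality and the Markov property, a Brownian motion started at $y$ stays in this set until time $R^4$ with probability at most $Ce^{-cR^2}$. It leaves the ball before time $R^4$ with probability at most $Ce^{-cR^2}$ as well. These bounds are uniform in $y$. Hence $v$ is bounded on $\mathcal G$, and the strong Markov property gives
\begin{equation}\label{vw}
w\le v\le w+Ce^{-cR^2}\|v\|_\infty .
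\end{equation}

In particular, $\|v\|_\infty\le(1+o(1))R^2/6$ on $\mathcal G$. On the other hand, $\|v_{\Omega_t}\|_\infty\ge\rin(t)^2/6$. Recall that $\|v_{\Omega_t}\|_\infty=t^{-2}\|v\|_\infty$ is non-increasing in $t$. The second limit in the theorem now follows from \eqref{inr} and the Borel--Cantelli lemma along geometric sequences.

For the first limit, take $x=2$ and put $\tilde w=w\wedge R^2$. By scaling and \eqref{vw}, on $\mathcal G$ we have
\[
t^2\mathcal T(\Omega_t)=t^{-3}\int_{\T_t}v=t^{-3}\int_{\T_t}\tilde w+o(1).
\]
Let $e_t=\E[v_{B(0;M/4)\setminus\I}(0)\wedge R^2]$. By monotone convergence, \eqref{void} and Brownian scaling,
\[
\lim_{t\to\infty}e_t=\int_0^\infty\E\big[e^{-\cp(\tilde\beta[0,s])}\big]ds=\int_0^\infty\E\big[e^{-\sqrt s\,\cp(\tilde\beta[0,1])}\big]ds=\mathfrak t .
\]
Apply Proposition \ref{comp} with $\rho=(\log t)^4$ to the events $\{\tilde w(y)>s\}$, and integrate over the levels $s$. This gives $\E[\tilde w(y)]=(1+O(1/\rho))e_t$. It also gives $\E[\tilde w(y)\tilde w(y')]=(1+O(1/\rho))e_t^2$ whenever $y,y'$ are at distance at least $\rho^3$. Closer pairs contribute $O(R^4\rho^9t^{-3})$ to the variance of $t^{-3}\int\tilde w$. That variance is therefore $O((\log t)^{-4})$, which is summable along geometric sequences. Chebyshev's inequality, the Borel--Cantelli lemma and the monotonicity of $t\mapsto\mathcal T(\Omega_t)$ finish the proof. \qed

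\appendix
\section{Appendix}

Let $\Xi$ be the capacity of a Brownian path run from the centre of the unit ball until it reaches the boundary. It is classical that $\Xi>0$ almost surely. Fix $x_0>0$ with $\P(\Xi\ge x_0)\ge\frac34$.

\begin{lemma}\label{a1}
There is a $c_1>0$ such that, for all $\ell>0$ and all integers $n\ge2$, a Brownian path run until it has moved a distance $\ell/2$ has capacity at least $c_1\ell/\log n$ with probability at least $1-e^{-n/8}$.
\end{lemma}

\begin{proof}
By scaling, we may take $\ell=2$ and start at the origin. For $0\le k<n$, let $\gamma_k$ be the piece of the path that starts at the first visit to the sphere of radius $k/n$ and ends after a displacement of $1/(3n)$. These pieces occupy disjoint time intervals before the exit from the unit ball. Their capacities are independent copies of $\Xi/(3n)$, and $\operatorname{dist}(\gamma_j,\gamma_k)\ge|j-k|/(3n)$.

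By Hoeffding's inequality, with probability at least $1-e^{-n/8}$ there are $m\ge n/2$ pieces with capacity at least $x_0/(3n)$. The average of their normalised equilibrium measures is a probability measure on the path. Its Newtonian energy is at most
\[
\frac1m\Big(\frac{3n}{x_0}+2\sum_{i=1}^n\frac{3n}{4\pi i}\Big)\le C\log n .\qedhere
\]
\end{proof}

The second lemma uses the scattering length of Kac and Luttinger \cite{KL}.

\begin{lemma}\label{a2}
Let $c_2=x_0/2$, and let $U$ be a finite union of cells of side $\ell$. Then
\[
\P\big(\cp(\I\cap2Z)<c_2\ell\text{ for each of these cells }Z\big)\le\exp\big(-4\pi(r(U)-\ell)\big).
\]
\end{lemma}

\begin{proof}
Say that a Brownian path $\tilde\beta$ \emph{blocks} if its intersection with $2Z$ has capacity at least $c_2\ell$ for some cell $Z$ of $U$. Split the path into episodes. An episode begins at the first time in $U$ after the previous episode has ended, and it ends after a displacement of $\ell/2$. The number $J$ of episodes is finite. All the time spent in $U$ belongs to episodes, and an episode that begins in $Z$ stays in $2Z$.

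Condition on the endpoints of the episodes and on the pieces of the path outside them. The episodes are then independent. By rotation invariance, conditioning on the exit point does not change the law of the capacity or of the duration of an episode. So each episode has capacity at least $c_2\ell$ with probability at least $\frac34$, and has mean duration $\ell^2/24$. The conditional probability of not blocking is at most $4^{-J}\le e^{-J/24}$. By Jensen's inequality,
\[
\P_x(\tilde\beta\text{ blocks})\ge f(x):=1-\E_x\Big[\exp\Big(-\ell^{-2}\int_0^\infty1_U(\tilde\beta(s))\,ds\Big)\Big].
\]

By the Feynman--Kac formula, $f$ is the Newtonian potential of $\ell^{-2}(1-f)1_U$. Let $\Gamma=\ell^{-2}\int_U(1-f)$. The integral of $f$ against the equilibrium measure of a large ball containing $U$ equals $\Gamma$. The number of paths of $\I$ that block is therefore Poisson with mean at least $\Gamma$, and the probability in the lemma is at most $e^{-\Gamma}$.

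Testing the equation $-\Delta f=\ell^{-2}(1-f)1_U$ with $f$ gives
\[
\Gamma=\int|\nabla f|^2+\ell^{-2}\int_U(1-f)^2 .
\]
By the P\'olya--Szeg\H o and Hardy--Littlewood inequalities, neither term increases when $f$ and $U$ are replaced by their Schwarz symmetrisations. For the ball of radius $r=r(U)$, the minimiser of this functional has $1-f$ proportional to $\sinh(|x|/\ell)/|x|$ inside the ball and $f=a/|x|$ outside it. Matching at $|x|=r$ gives $a=r-\ell\tanh(r/\ell)$, and the minimum equals $4\pi a$. Hence $\Gamma\ge4\pi(r-\ell)$.
\end{proof}

\end{document}
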